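\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\bk{\mathbf k}
\newcommand\bm{\mathbf m}
\newcommand\bn{\mathbf n}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cY{\mathcal Y}
\newcommand\bs{\backslash}
\DeclareMathOperator\Hol{Hol}
\newcommand\head[1]{\bigskip\noindent{\it #1}}

\begin{document}
\title{The stable range for holomorphic spheres in loop group flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

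\begin{abstract}
Hurtubise and Murray showed that the based holomorphic spheres in a flag manifold $LG/P$ approximate its double loop space, through a range growing at an unspecified linear rate with the smallest of the degrees. We find the best rate for every simple group $G$ and every parabolic $P$. It is one of $1,2,10/3,4,5,6,8,12$, and is read off from the extended Dynkin diagram. For $G\ne G_2$ we give the exact stable range in every multi-degree, apart from an explicit family of parabolics where at most two dimensions remain in doubt. For the special linear and symplectic groups the answer is exact for all parabolics.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Since the work of Atiyah \cite{A} and Donaldson \cite{Do}, framed instantons on the four-sphere can be studied as holomorphic spheres in a flag manifold of a loop group. The conjecture of Atiyah and Jones \cite{AJ} then becomes a relative of Segal's theorem on rational functions \cite{Se}. It was proved in the limit of large charge in \cite{T,Gr}, and with a range for the classical groups in \cite{BHMM2,Ki,Ti}; finite dimensional flag manifolds are treated in \cite{MM1,MM2,BHMM1,BHM}. Hurtubise and Murray \cite{HM} carried the theory over to every group and every parabolic. They show that
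$$\iota_\bk:\Hol^*_\bk(\PP^1,LG/P)\longrightarrow\Omega^2_\bk(LG/P)$$
is an isomorphism on $\pi_j$ for $j\le[\min(1/2,c)\,\ell]-s-2$. Here $\ell$ is the smallest entry of the multi-degree $\bk$, $s$ is the rank of $\pi_3(LG/P)$, and $c>0$ comes from a resolution of singularities and is not computed.

Our purpose is to find the true range. We attach a slope $d_i$ to each node of the extended Dynkin diagram, and show that the best coefficient of $\ell$ is the least slope among the nodes crossed by $P$. It is at least $2$ unless $G$ is symplectic. For most parabolics we prove more: the largest integer $\rho$ such that $\iota_{\bk'}$ is $\rho$-connected for all $\bk'\ge\bk$ is exactly
$$\min_i\,d_i(k_i+1)-1 .$$
This formula does not hold universally. It is too large by one for the full flag manifold of $LSl(r)$, $r\ge3$, precisely when all the degrees are equal, and $3$-torsion gives one node of $G_2$ the slope $10/3$. Theorems \ref{multi} and \ref{diag} contain the statements, including the cases in which we determine the range only to within a few dimensions.

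The proof projects a map to the flag manifold of a Levi subgroup, usually a projective space, and stratifies by the degree of the projection. The idea descends from the stratifications of Mann and Milgram \cite{MM1,MM2} and from the reduction to rank one behind the Gindikin--Karpelevich formula (see \cite{BFK}). The codimensions come from a flatness theorem of Braverman, Finkelberg and Gaitsgory \cite{BFG}. They bound the cells of a module of chains, and we pass from cells to stability in the manner of \cite{GKR}. The theorem of \cite{HM} is used to identify the limit. For instantons of the classical groups, the slopes $1,2,4$ are those suggested by the large rank limits $BO(k)$, $BU(k)$, $BSp(k)$ of \cite{Ki,Ti,BS}.

\section{Parabolic subgroups and their slopes}

Let $G$ be simple and simply connected, with compact form $K$; the semi-simple case follows by taking products. We count $Sl(2)$ and $Spin(5)$ as symplectic and $Spin(6)$ as $Sl(4)$. Let $I$ be the extended Dynkin diagram, with simple roots $\alpha_i$ and fundamental weights $\Lambda_i$, viewed as functions on the coroots. A node is an \emph{end} if it has one neighbour, and is \emph{interior} otherwise. If there is only one root length, all nodes are long. A proper parabolic $P$, standard or exotic, is given by a non-empty set $J\subset I$ of crossed nodes. We write
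$$X=X_J=LG/P,\qquad M_\bk=M^J_\bk=\Hol_\bk(X),\qquad \bk\in\NN^J,$$
where $\Hol$ always denotes based holomorphic maps from $\PP^1$.

A \emph{tail} of length $a$ at $i$ is a sequence of distinct nodes $i=i_1,\dots,i_a$ with
\begin{equation}\label{tail}
\alpha_{i_b}=-\Lambda_{i_{b-1}}+2\Lambda_{i_b}-\Lambda_{i_{b+1}}\qquad(1\le b<a,\ \Lambda_{i_0}=0).
\end{equation}
Any node is a tail of length one. The table assigns to each node a tail of length $a_i$, a subdiagram $\Theta_i$ containing that tail, and a \emph{slope} $d_i$. The fourth column is the flag manifold of $\Theta_i$ with $i$ crossed.
$$
\begin{array}{l|c|c|c|c}
\text{node }i&a_i&\Theta_i&\text{flag manifold}&d_i\\ \hline
\text{end, $G$ symplectic}&1&A_1&\PP^1&1\\
\text{interior}&1&A_2\text{ or }C_2&\PP^2\text{ or }\PP^3&2\\
\text{long end, types }B,D,E&a&A_{a+1}&\PP^{a+1}&2a\\
\text{short end, type }B&2&C_2&\PP^3&4\\
\text{long end, }F_4&3&A_3&\PP^3&5\\
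\text{short end, }F_4&3&C_3&\PP^5&6\\
\text{long end, }G_2&2&A_2&\PP^2&10/3\\
\text{short end, }G_2&2&G_2&\text{quadric }Q^5&4
\end{array}
$$
In the second row, $\Theta_i$ consists of $i$ and any neighbour which is not shorter. In the third, the tail runs up to and includes the nearest branch node, and $\Theta_i$ contains in addition any one further long neighbour of that node. Thus $a=2$ in types $B$ and $D$, while the three ends have $a=3,3,3$ for $E_6$, $a=4,4,2$ for $E_7$ and $a=6,3,2$ for $E_8$. In the first six rows,
\begin{equation}\label{slope}
d_i=\min(2m-1,\,2a_i),\quad\text{where $\PP^m$ is the flag manifold.}
\end{equation}

We call $J$ \emph{saturated} if $G$ is not symplectic and $J$ contains all the long nodes, or if $G$ is $Spin(7)$ or $Spin(8)$ and $J$ contains all the long ends. A map is $q$-connected if it is bijective on $\pi_j$ for $j<q$ and surjective on $\pi_q$. The \emph{stable range} $\rho(\bk)$ is the largest $q$ such that $\iota_{\bk'}$ is $q$-connected whenever $k'_i\ge k_i$ for all $i$.

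\begin{theorem}\label{multi}
Let $G\ne G_2$, let $\bk\in\NN^J$, and set $\kappa=\min_{i\in J}d_i(k_i+1)$.

(i) If $J$ is not saturated, then $\rho(\bk)=\kappa-1$.

(ii) If $J$ is saturated and $G\ne Spin(7),Spin(8)$, then again $\rho(\bk)=\kappa-1$, unless $2(k_i+1)=\kappa$ at every long interior node. In that case $\rho(\bk)$ is $\kappa-1$ or $\kappa-2$, and it is $\kappa-2$ for $G=Sl(r)$.

(iii) If $J$ is saturated and $G=Spin(7)$ or $Spin(8)$, then $\kappa-3\le\rho(\bk)\le\kappa-1$.
\end{theorem}

The best range depending only on the smallest degree is $\rho(\ell)=\rho(\ell,\dots,\ell)$.

\begin{theorem}\label{diag}
Let $G$ be any simple group and let $d=\min_{i\in J}d_i$. If $d$ is an integer, then $\rho(\ell)=d(\ell+1)-1$ when $J$ is not saturated, and $\rho(\ell)$ is this number or one less when $J$ is saturated. If $d=10/3$, then for all $m\ge0$
$$\rho(3m)=10m+2,\qquad 10m+6\le\rho(3m+1)\le\rho(3m+2)=10m+9.$$
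In all cases $\rho(\ell)/\ell$ tends to $d$.
\end{theorem}

It will be convenient to write $\nu(\bk)=\nu^J(\bk)$ for one plus the connectivity of $\iota_\bk$. For $S\subset J$, $\nu^S(\bk)$ refers to $X_S$ and the restriction $\bk_S$, with $\nu^\emptyset=\infty$.

\section{Principal parts and change of parabolic}

The general constructions of Sections 3--5 apply to finite Dynkin diagrams as well as to extended ones, and we shall need both.

\head{i) Known results.}
Let $V_i$ be the irreducible module with highest weight vector $v_i$ of weight $\Lambda_i$, and $\hat V_i$ the product of its weight spaces. As in \cite{BFG} we use the formal model $X\subset\prod_{i\in J}\PP(\hat V_i)$, which has the same weak homotopy type and the same based holomorphic spheres as the model $LG^\infty/P^\infty$ of \cite{HM}. The pro-unipotent radical $U=U_J$ of the opposite parabolic acts simply transitively on the big cell through the base point $o$. A holomorphic curve meeting this cell is $u\cdot o$, with $u$ meromorphic. Its \emph{principal part} at a pole is the germ of $u$ modulo left multiplication by holomorphic maps into $U$. Its \emph{multiplicity} there is the vector of pole orders of the $uv_i$, $i\in J$.

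For a space $Z$ of based maps, $Z(D)$ denotes those with all poles in $D\subset\CC$. We write $|\bk|=\sum k_i$, and take the following from the literature.

\smallskip
(P1) (\cite[\S5]{HM}, \cite[\S2]{BFG}, \cite{Gr}.) The space $M_\bk$ is a smooth connected variety. Its points correspond, also in families, to configurations of principal parts in $\CC$ of total multiplicity $\bk$. For disjoint open rectangles $D,D'$, the union of configurations is an open embedding $M_\bk(D)\times M_\bm(D')\to M_{\bk+\bm}$. Since $U$ is contractible, it agrees up to homotopy with the loop sum.

(P2) (\cite[\S\S2, 15]{BFG}.) If $J=I$, the map $M_\bk\to\prod_i SP^{k_i}(\CC)$ recording the poles is flat. Hence the maps with exactly $s$ distinct poles have codimension $|\bk|-s$.

(P3) (\cite[\S6]{HM}, \cite[Theorem B]{BHM}.) $\nu(\bk)\to\infty$ as $\min k_i\to\infty$.

(P4) (\cite{Se,CCMM}.) For $\PP^m$, the map $\iota_k$ is $(2m-1)k$-connected and is injective in homology, and $\pi_1\Hol_k(\PP^1)=\ZZ$ for $k\ge1$. Stably, $\Hol_k(\PP^m)$ is the wedge over $1\le n\le k$ of the Snaith summands $\mathcal D_n=F(\CC,n)_+\wedge_{\Sigma_n}(S^{2m-1})^{\wedge n}$ of $\Omega^2S^{2m+1}$. Here $F(\CC,n)$ is the ordered configuration space.

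\smallskip
We also use the standard solution of the Cousin problem.

\begin{lemma}\label{cousin}
Consider a tower of bundles over $\PP^1$, each a torsor over the preceding one under a vector bundle $\cV_j$ on $\PP^1$. Suppose that $H^1(\cV_j(-1))=0$ for all $j$ and that $\cV_j$ is trivial for large $j$. Then the sections with a given value at $\infty$ form a finite iterated affine space, and in a family they form a finite iterated affine bundle.
\end{lemma}
\begin{proof}
At each stage the lifts of a section are a torsor under $H^0(\cV_j(-1))$. This has constant rank in families and vanishes for large $j$.
\end{proof}

\head{ii) Sending degrees to infinity.}
A node with very large degree behaves as though it were not crossed.

\begin{proposition}\label{uncross}
Let $\emptyset\ne S\subset J$, and fix $\bk_S$ and an integer $q$. If the other entries of $\bk$ are large enough, then:

(a) There is an affine space $\Gamma$ of polynomial maps $\CC\to U_J$ such that sending $(h,\psi)$ to the principal parts of the projection of $h\psi$ to $X_S$ is a surjective holomorphic submersion $\Gamma\times M^J_\bk\to M^S_{\bk_S}$.

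(b) $\min(\nu^J(\bk),q)=\min(\nu^S(\bk),q)$.
\end{proposition}
\begin{proof}
The fibre $\Phi$ of $X_J\to X_S$ is a flag manifold of the Levi subgroup $L$ with diagram $I\setminus S$. Its big cell is $U_\Phi=U_J\cap L$, and $U_J=U_S\rtimes U_\Phi$. For $f=u\cdot o\in M^S_{\bk_S}$, the bundle $f^*X_J$ has structure group $L$ and is trivialised away from the poles by $u$. In this trivialisation the opposite Borel subgroup of $L$ defines a reduction, which extends across the poles. We obtain a bundle of groups $\cU$, with fibre $U_\Phi$, acting simply transitively on a big cell in each fibre of $f^*X_J$. The Lie algebra of $\cU$ is filtered by line bundles, one for each root. The divisors at infinity of $X_J$ indexed by $J\setminus S$ pull back to those of these cells, plus fibres of some total multi-degree $\mathbf c(f)$. Both $\mathbf c(f)$ and the degrees of the line bundles are constructible functions of $f$, and so are bounded.

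Let $x$ be the coordinate on $\PP^1$. Modify all the bundles at $x=\infty$ by $x^\lambda$, for a fixed cocharacter $\lambda$ of $L$ which raises the degree of each line bundle and makes it non-negative. Let $\tilde M$ be the space of pairs consisting of $f$ and a based holomorphic section of the modified bundle, whose poles as a map $\CC\to X_J$ have total multiplicity $\bk$.

Such a pair is a product $uu_\Phi$ of rational maps into $U_S$ and $U_\Phi$, with $u$ and $x^\lambda u_\Phi x^{-\lambda}$ tending to $1$ at infinity. Write $u_\Phi=hu'_\Phi$ with $h$ polynomial and $u'_\Phi(\infty)=1$. The condition on $u_\Phi$ becomes the same condition on $h$. It bounds the degrees of the exponential coordinates of $h$, and defines $\Gamma$. The pair is determined by $h$ and by the map $\psi\in M^J_\bk$ with the same principal parts. These may be prescribed freely: the pair is obtained from $h\psi$ by removing, on the left, the polynomial part of its $U_S$ factor. Thus $\tilde M\cong\Gamma\times M^J_\bk$, and the map in (a) is the projection of $\tilde M$. Along any section the Lie algebra of $\cU$ maps generically onto the vertical tangent bundle $T$. Hence $H^1(T(-1))=0$, and the projection is a submersion.

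Fix $f$ and trivialise the reduction over $\CC$. Taking principal parts maps the fibre of $\tilde M$ to $\Hol_{\bk_{J\setminus S}-\mathbf c(f)}(\Phi)$. The sections with given principal parts are those of a $\cU$-torsor, so by Lemma \ref{cousin} this map is an iterated affine bundle. In particular the fibre is non-empty, which proves (a).

Let $\cE$ and $\tilde\cE$ be the fibrations over $M^S_{\bk_S}$ formed by the based continuous sections, of the given degree, of the original and the modified bundles. Restriction to large discs $D$ identifies either fibre, up to weak equivalence, with a component of the space of maps $(D,\partial D)\to(\Phi,U_\Phi)$, that is, of $\Omega^2\Phi$. So $\cE\subset\tilde\cE$ is an equivalence. A holomorphic section differs from the based map with the same principal parts by a map of $\CC$ into the contractible group $U_\Phi$. On fibres, then, $\tilde M\to\tilde\cE$ is equivalent to the inclusion $\iota$ for $\Phi$, which by (P3) is as highly connected as we wish.

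A submersion is a Serre microfibration, and a fibrewise $n$-connected map from a Serre microfibration to a Serre fibration is $n$-connected \cite{Ra}. Restricting to $h=1$, we find that $M^J_\bk\to\cE$ is highly connected. Since $\cE\to\Omega^2_\bk X_J$ is the pull-back of $\iota_{\bk_S}$ along a fibration, (b) follows.
\end{proof}

\section{Projections to Levi subgroups}

\noindent{\it i) The strata.}
Fix a proper subdiagram $\Theta\subset I$. Let $L$ be its Levi subgroup, $N=U_{I\setminus\Theta}$, and $X^\Theta=L\cdot o$. The homomorphism $U\to U\cap L$, with kernel $U\cap N$, turns $f\in M_\bk$ into a based map $f_\Theta$ to $X^\Theta$.

Over $\CC$, write $f_\Theta=g\cdot o$ with $g:\CC\to L$ holomorphic. As $L$ normalises $N$, the curve $f'=g^{-1}f$ lies generically in $N\cdot o$, so $f'=u'\cdot o$ with $u'$ meromorphic into $U\cap N$. The vectors $gu'v_i$ and $gv_i$ have the same coefficient of $v_i$. Dividing by it, we see that at every point
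\begin{equation}\label{additive}
\operatorname{mult}(f)=\operatorname{mult}(f_\Theta)+\operatorname{mult}(f').
\end{equation}
Let $\cS_{\bn,\bm}\subset M_{\bn+\bm}$ be the set where $f_\Theta$ has degree $\bn$; here $\bn$ is supported on $\Theta\cap J$. The degree of $f_\Theta$ can only drop under specialisation. So $\cS_{\bn,0}$ is open, and the set $Y_\bm=\cS_{0,\bm}$ where $f_\Theta$ is constant is closed. Both indices add under unions of configurations.

\begin{proposition}\label{strata}
The map $\cS_{\bn,0}\to\Hol_\bn(X^\Theta)$ is a homotopy equivalence. For disjoint open rectangles $D,D'$, the open embedding
$$\cS_{\bn,0}(D)\times Y_\bm(D')\longrightarrow\cS_{\bn,\bm}$$
is a homotopy equivalence, and is an isomorphism on compactly supported cohomology with any local coefficients.
\end{proposition}
\begin{proof}
Over a small ball $B\subset\Hol_\bn(X^\Theta)$ we can choose $g$ holomorphically in $f_\Theta$, by Grauert's theorem. The principal parts of $f'$ define a point $y\in Y_\bm$. We claim that $f\mapsto(f_\Theta,y)$ is an iterated affine bundle over $B\times Y_\bm$.

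The maps with given $(f_\Theta,y)$ are those which have the form $ghy$ on $\CC$, with $h$ holomorphic into $U\cap N$, and which near $\infty$ are based sections of the pull-back by $f_\Theta$ of the bundle $N\cdot X^\Theta\to X^\Theta$. Grade the Lie algebra of $N$ by the number of simple roots outside $\Theta$. The pieces $\mathfrak n_j$ are finite dimensional $L$-modules. Dividing by the corresponding normal subgroups of $N$ exhibits our maps as the sections of a tower of torsors, in which $\cV_j$ is the pull-back of the homogeneous bundle with fibre $\mathfrak n_j/(\mathfrak n_j\cap\mathfrak p)$. This is a quotient of a trivial bundle, and it is trivial for large $j$ because $N\cap P$ is finite dimensional. Lemma \ref{cousin} gives the claim, and with it the first assertion.

By \eqref{additive}, the image of the embedding is the set where $f_\Theta$ has its poles in $D$ and $y$ has its poles in $D'$. Dilation towards the centre of $D'$, by a factor depending continuously on the poles, is an isotopy through open embeddings from the identity of $Y_\bm$ to a homeomorphism onto $Y_\bm(D')$. The same applies to $\Hol_\bn(X^\Theta)$ and $D$. Our embedding is therefore a map of fibre bundles having the two stated properties on the base and on the fibre. The homotopy sequence and the Leray spectral sequence finish the proof.
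\end{proof}

\begin{corollary}\label{abelian}
The group $\pi_1(M_\bk)$ is abelian.
\end{corollary}
\begin{proof}
Take $\Theta=\{i\}$ with $k_i>0$, and let $\bm$ be $\bk$ with $k_i$ replaced by $0$. Then $Y_\bm=M_\bm$, so a Zariski open subset of $M_\bk$ is equivalent to $\Hol_{k_i}(\PP^1)\times M_\bm$. Thus $\pi_1(M_\bk)$ is a quotient of $\ZZ\times\pi_1(M_\bm)$, and induction applies.
\end{proof}

\head{ii) Their codimensions.}

\begin{proposition}\label{codim}
The complex codimension of $Y_\bm$ in $M_\bm$ is at least $\sum_{i\in\Theta\cap J}m_i$. If $\Theta$ contains a tail of length $a$ at $i\in J$, it is at least $am_i$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{uncross}(a) to $J\subset I$. The inverse image of $Y_\bm$ is $\Gamma\times Y'$, where $Y'$ consists of the maps $f$ to the full flag manifold for which $f_\Theta$ has degree zero at the nodes of $J$. It suffices to bound the codimension of $Y'$. By (P2) we must bound from below the sum of $|\gamma|-1$ over the multiplicities $\gamma\in\NN^I$ of the poles of $f\in Y'$.

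Let $\gamma'\le\gamma$ be the multiplicity of $f'=u'\cdot o$ at such a pole. By \eqref{additive}, $\gamma'_i=\gamma_i$ for $i\in J$. If $\gamma'$ vanishes outside $\Theta$, the projection of $f'$ to $X_{I\setminus\Theta}$ stays in the big cell, so $u'$ is holomorphic and $\gamma'=0$. In every case, therefore,
$$|\gamma|-1\ge\sum_{j\in\Theta}\gamma'_j .$$
This proves the first bound.

For the second, number the tail $1,\dots,a$. It is enough to show that $\gamma'_b\le\gamma'_{b+1}$ for $b<a$. The nodes $1,\dots,b$ give a copy of $\mathfrak{sl}(b+1)$, under which $v_1$ and $v_b$ generate the standard representation and its dual. The invariant vector in their tensor product is a highest weight vector of $V_1\otimes V_b$. By \eqref{tail} its weight is $\Lambda_1+\Lambda_b-\alpha_1-\dots-\alpha_b=\Lambda_{b+1}$, so it generates a copy of $V_{b+1}$. On $V_1$, the coordinate of weight $\Lambda_1-\alpha_1-\dots-\alpha_b$ is $N$-invariant, as these roots lie in $\Theta$. Contraction with it is an $N$-equivariant linear map $\hat V_{b+1}\to\hat V_b$ taking $v_{b+1}$ to a non-zero multiple of $v_b$. The pole order of $u'v_b$ is thus at most that of $u'v_{b+1}$.
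\end{proof}

\section{Modules of chains, and stabilisation}

\noindent{\it i) The algebra of chains.}
The group $\pi=\pi_1(\Omega^2X)$ is finitely generated and abelian. A character $\pi\to\FF^\times$, with $\FF$ a field, defines local systems on all our spaces. We have $\nu(\bk)\ge q$ if and only if $H_j(\Omega^2_\bk X,M_\bk)=0$ for $j<q$ with all such coefficients. Indeed, the first non-zero relative homology group with coefficients in $\ZZ[\pi]$ is a finitely generated module, and so is detected by a residue field; Corollary \ref{abelian} and the Hurewicz theorem do the rest. From now on we fix a character and omit it from the notation.

The pairs consisting of $t\ge0$ and a configuration in $(0,t)\times(0,1)$ form a monoid under juxtaposition, with components equivalent to the $M_\bk$. By (P1) the local systems are multiplicative, up to a choice of scalars. The obstruction to an associative choice lies in $H^3(\NN^J;\FF^\times)=\operatorname{Hom}(\Lambda^3\ZZ^J,\FF^\times)$, and is the alternation of the associator. Moving one rectangle around another gives a braiding, and the hexagon identity shows that this alternation is trivial. The chains on the monoid therefore form a differential graded algebra $R=\bigoplus R_\bk$. We call $\bk$ the \emph{weight}. Tensor products of modules are understood to be derived.

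A complex graded by weights \emph{vanishes below} $\mu(\bm)$ if its homology in weight $\bm$ is zero in degrees less than $\mu(\bm)$. With a single weight $m$, it has \emph{slope at least $s$} if it vanishes below $sm$.

Given $\Theta$, the strata $\cS_{\bn,0}$ define a subalgebra $R^\Theta$, which maps quasi-isomorphically to the algebra of $X^\Theta$. Put
$$\cY_p=\bigoplus_{|\bm|=p}C_*(M_\bm,M_\bm\setminus Y_\bm).$$
This vanishes below twice the codimension of $Y_\bm$. The open sets $\bigcup_{|\bm|\le p}\cS_{\bn,\bm}$ filter $R$ by $R^\Theta$-bimodules. Poincar\'e duality identifies the homology of the graded pieces with the compactly supported cohomology of the strata. So Proposition \ref{strata} says that multiplication gives quasi-isomorphisms, of left and right modules respectively,
\begin{equation}\label{free}
R^\Theta\otimes\cY_p\ \simeq\ \operatorname{gr}_pR\ \simeq\ \cY_p\otimes R^\Theta .
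\end{equation}

For $i\in J$, let $\sigma_i$ be a fixed map of degree one to the line $X^{\{i\}}$. Multiplication by $\sigma_i$ is the stabilisation map of \cite{HM}. For a product $\tau$ of such elements, $\tau\bs R$ denotes the cone of left multiplication by $\tau$, a right module, weighted by the target. By (P4),
\begin{equation}\label{proj}
\text{for $\PP^m$, the cone $\sigma\bs R$ has slope at least $2m-1$.}
\end{equation}
For $m=1$ this uses the connectivity of $\iota_k$. For $m>1$ the spaces are simply connected and it uses the splitting.

\head{ii) One node at a time.}
Suppose that $i\in J$ is in one of the first six rows of the table and that $\Theta=\Theta_i$ can be chosen to contain no other crossed node. We then call $i$ \emph{removable}. By \eqref{free}, $\sigma_i\bs R$ is filtered by the complexes $(\sigma_i\bs R^\Theta)\otimes\cY_p$. By \eqref{proj}, Proposition \ref{codim} and \eqref{slope}, it vanishes below $d_im_i$. Stabilising repeatedly at $i$ and using Proposition \ref{uncross}(b), or (P3) if $J=\{i\}$, we obtain
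\begin{equation}\label{remove}
\nu^J(\bk)\ge\min\bigl(d_i(k_i+1),\ \nu^{J\setminus\{i\}}(\bk)\bigr).
\end{equation}

\begin{proposition}\label{unsat}
If $G\ne G_2$ and $J$ is not saturated, then $\nu(\bk)\ge\kappa$.
\end{proposition}
\begin{proof}
No subset of $J$ is saturated, so by \eqref{remove} it suffices to find one removable node. A crossed end of a symplectic diagram is removable. In all other cases there is an uncrossed long node $b$.

If some interior node is crossed, take one nearest to $b$. Its neighbour on a shortest path to $b$ is uncrossed and is not shorter, so it is removable. If only ends are crossed, each of them is removable, since $\Theta_i\setminus\{i\}$ can be chosen to consist of interior nodes. The only exceptions to this last choice are the long ends for $Spin(7)$ and $Spin(8)$. There $\Theta_i$ must contain a second long end, and by hypothesis an uncrossed one exists.
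\end{proof}

\head{iii) Several nodes at a time.}
When no node is removable, we stabilise on the left and on the right together.

\begin{lemma}\label{twosides}
Let $\Theta,\Theta'$ be proper subdiagrams with no crossed node in common, and let $S=(\Theta\cup\Theta')\cap J$. Suppose that either

(a) each has one crossed node and contains a tail of length $a$ there, and $\sigma\bs R^\Theta$, $\sigma\bs R^{\Theta'}$ have slope at least $a$; or

(b) they are of types $A_1\times A_1$ and $A_1$, with all nodes crossed, and $a=1$.

\noindent Then
$$\nu^J(\bk)\ge\min\Bigl(a\sum_{i\in S}(k_i+1)+1-|S|,\ \min_{\emptyset\ne T\subset S}\bigl(\nu^{J\setminus T}(\bk)+1-|T|\bigr)\Bigr).$$
\end{lemma}
\begin{proof}
As an $(R^\Theta,R^{\Theta'})$-bimodule, $R$ has a minimal semi-free model, whose generators are a basis for the homology of $\FF\otimes_{R^\Theta}R\otimes_{R^{\Theta'}}\FF$. Here $\FF$ is the augmentation module, in weight zero. By \eqref{free} and Proposition \ref{codim}, $\FF\otimes_{R^\Theta}R$ vanishes below $2a\sum_{\Theta\cap J}m_i$. The bar construction over $R^{\Theta'}$ preserves this bound, since $R^{\Theta'}$ has no weight at these nodes. The symmetric bound holds too. Averaging the two, a generator of weight $\bm$ has degree at least $a\sum_Sm_i$.

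Take $t$ large. Form the cube of stabilisations by $\sigma_i^t$, $i\in S$, acting on the left for $\Theta$ and on the right for $\Theta'$. In case (b) the two left multiplications are made to commute by placing the new poles in separate boxes along the left edge. The cone of $\sigma_i^t$ on the algebra of the relevant flag manifold, starting from weight $p\in\ZZ$, vanishes below $a(p+1)$. Filtering by the generators above, we see that the total cofibre of the cube with initial vertex $R_\bk$ vanishes below $a\sum_S(k_i+1)$.

Now map the whole cube to the chains on $\Omega^2X$, and let $Z_T$ be the cone at the vertex $T\subset S$. For $T\ne\emptyset$, Proposition \ref{uncross}(b) and (P3) show that, in any fixed range, $Z_T$ vanishes below $\nu^{J\setminus T}(\bk)$. The total cofibre of the $Z_T$ is the suspension of the previous one, and is filtered by the $Z_T$ suspended $|S|-|T|$ times. The bound for $Z_\emptyset$ follows.
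\end{proof}

\begin{proposition}\label{pair}
Let $\Theta$ be a proper subdiagram of type $A_{a+1}$ whose crossed nodes are its two extremities $i,j$, and which contains a tail of length $a$ at each of them. Put
$$\mu(\bk)=\min\bigl(2a(k_i+1),\ 2a(k_j+1),\ a(k_i+k_j+2)-1\bigr).$$
Then $\nu^J(\bk)\ge\min(\mu(\bk),\nu^{J\setminus\{i,j\}}(\bk))$.
\end{proposition}
\begin{proof}
For the manifold $X^\Theta$ itself, we have $\nu\ge\mu$ by \eqref{proj} and Lemma \ref{twosides}(a), applied to the two subdiagrams of type $A_a$.

In general, let $\tau=\sigma_i^t\sigma_j^t$ with $t$ large. By \eqref{free}, the cone of $\tau$ on $R_\bk$ is filtered by tensor products of its cone on $R^\Theta_{\bk-\bm}$ with $C_*(M_\bm,M_\bm\setminus Y_\bm)$. The second factor vanishes below $2a\max(m_i,m_j)$. If $m_i>k_i$ or $m_j>k_j$, this is already at least $\mu(\bk)$. Otherwise the first factor vanishes below $\mu(\bk-\bm)$, and $\mu(\bk-\bm)+2a\max(m_i,m_j)\ge\mu(\bk)$. We conclude by Proposition \ref{uncross}(b) or (P3).
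\end{proof}

\head{iv) Algebras generated by simple poles.}
Let $J$ be a single node, and take the trivial character. For a complex $V$, set
$$\cA(V)=\bigoplus_nC_*(F(\CC,n))\otimes_{\Sigma_n}V^{\otimes n}.$$
Using configurations in rectangles as before, this is an algebra. It is quasi-isomorphic to $\FF$ if $V$ is acyclic. Translating simple poles to the points of a configuration extends any chain map from $V$ to the chains on the space of simple principal parts to an algebra map $\cA(V)\to R$.

For $\PP^m$, the simple principal parts are the residues in $\CC^m\setminus0$. Let $\xi$ be a fundamental cycle of the unit sphere, and $\cA=\cA(\FF\xi)$.

\begin{lemma}\label{snaith}
For $\PP^m$, the composite $\cA\to R\to\sigma\bs R$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Fix an open real ray in $\CC^m\setminus0$ missing the residue of $\sigma$. Let $W\subset M_n$ consist of the maps with $n$ simple poles, all with residues on this ray. It is closed: in a convergent sequence the sum of the residues is bounded, hence so is each residue, and a collision or a vanishing residue would lower the degree. Also $W$ misses the image of stabilisation. By excision, $\cA_n\to C_*(M_n,M_n\setminus W)$ is a quasi-isomorphism, both sides computing $\tilde H_*(\mathcal D_n)$. So $\cA_n\to(\sigma\bs R)_n$ is injective in homology, and by (P4) the dimensions agree.
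\end{proof}

We need $E=\sigma\bs R$ as a left module. Realise it as the chains on configurations in $(0,t)\times(0,2)$, relative to those made of an element of the monoid and a translate of $\sigma$ with its pole anywhere in $(0,t)\times(1,2)$. This is a bimodule. By \eqref{free} and the five lemma, it is filtered as a left $R^\Theta$-module by the $E^\Theta\otimes\cY_p$, where $E^\Theta=\sigma\bs R^\Theta$. If $X^{\Theta_i}$ is a projective space, Lemma \ref{snaith} and Proposition \ref{codim} give:
\begin{equation}\label{cells}
\begin{gathered}
\text{$E$ is obtained from $\cA$ by attaching free $\cA$-cells in order of weight,}\\
\text{and a cell of weight $p\ge1$ has degree at least $2a_ip$.}
\end{gathered}
\end{equation}

Three kinds of node have $X^{\Theta_i}=\PP^a$ with $a=a_i$: the long ends for $Sp(r)$, $G_2$ and $F_4$, with $a=1,2,3$. For each of them $X\simeq\Omega K$, and $\pi_{2a+2}(K)$ is $\ZZ/2$, $\ZZ/3$, $\ZZ/2$ respectively \cite{Mi}. By \eqref{cells}, $\nu(k)\ge(2a-1)(k+1)$, and $\xi$ generates $H_{2a-1}(M_1)$. The cases $k=0,1$ and the Hurewicz theorem then show that
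\begin{equation}\label{bottom}
H_{2a-1}(M_1)\to\pi_{2a+2}(K)\otimes\FF\quad\text{is onto, and is bijective if $a>1$.}
\end{equation}

\head{v) The group $G_2$.}
Put $\varphi(n)=4n-\lfloor n/3\rfloor-\lceil n/3\rceil$, the integer nearest to $10n/3$.

\begin{proposition}\label{gtwo}
If $J$ is the short end of the diagram of $G_2$, then $\nu(k)\ge4(k+1)$. If $J$ is the long end, or both ends, then $\nu(\bk)\ge\varphi(\min k_i+1)$.
\end{proposition}
\begin{proof}
We first extend \eqref{cells} to the short end, with $\cA$ the algebra for $\PP^2$. The quadric $Q^5$ is also a flag manifold of $SO(7)$. Its subdiagram $A_2$, a tail of length two, gives the projection to the plane $\PP^2\subset Q^5$ spanned by the three highest weights, and a filtration satisfying \eqref{free}.

That statement uses principal parts for the group of translations of the big cell $\CC^5$. The unipotent radical for $G_2$ is another subgroup of the maximal unipotent subgroup of $SO(7)$. It acts simply transitively on $\CC^5$ by affine maps, and by translations on the quotient $\CC^2$. Conjugating by dilations deforms it to the translation group through groups with the same properties. The union of configurations varies continuously in this family, by Lemma \ref{cousin}, and always adds the degrees of the projections to $\PP^2$. So the two products are homotopic through filtered maps, and \eqref{free} holds for both. Thus $E^\Theta$ has the form \eqref{cells} with $a_i=2$, and by Proposition \ref{codim} so has $E$.

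For either end, $M_k$ has a Zariski open subset equivalent to $\Hol_k(\PP^2)$, so it is simply connected and only the trivial character occurs. Suppose that $\xi=\partial w$ in the chains on the simple principal parts, a space equivalent to $M_1$. Then $\cA\to R$ factors through $\cA'=\cA(\FF\xi\oplus\FF w)\simeq\FF$. The composite
$$E\longrightarrow\FF\otimes_\cA E\longrightarrow\FF\otimes_{\cA'}E$$
is a quasi-isomorphism. The middle term has slope at least $4$ by \eqref{cells}, and hence so has $E$.

At the short end this applies to every field. Indeed, the Levi subgroup $Sl(3)$ acts by its standard representation on the first graded piece of $V_i$ below $v_i$. The translates of the line $X^{\{i\}}$ therefore fill a linear $\PP^3\subset X$ containing our plane, and $\xi$ bounds in $\Hol_1(\PP^3)\simeq S^5$.

At the long end it applies, by \eqref{bottom}, unless $\FF$ has characteristic $3$. In that case, by \cite{CLM}, $H_*(\cA)=H_*(\Omega^2S^5)$ is the free graded commutative algebra on classes of
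\begin{equation}\label{modthree}
(\text{weight},\text{degree})=(3^j,\,4\cdot3^j-1),\ j\ge0,\qquad(3^j,\,4\cdot3^j-2),\ j\ge1.
\end{equation}
So $\cA$ vanishes below $\varphi(n)$ in weight $n$. As $\varphi(n-p)+4p\ge\varphi(n)$, the same is true of $E$.

When both ends are crossed, apply Lemma \ref{twosides}(a) with $a=2$ to the two subdiagrams in the table. Their cones have slope at least $3$, and $4n-1\ge\varphi(n)$ for $n\ge1$.
\end{proof}

\head{vi) The lower bounds in Theorems \ref{multi} and \ref{diag}.}
The bounds we have obtained for $\nu(\bk)$ increase with $\bk$, so they also bound $\rho(\bk)+1$. For unsaturated $J$ use Propositions \ref{unsat} and \ref{gtwo}; for $G_2$, a crossed interior node is first removed by \eqref{remove}.

Let $J$ be saturated. If all long nodes are crossed, then $d=2$. Apply Proposition \ref{pair} with $a=1$ to two adjacent long nodes $i,j$. The set $J\setminus\{i,j\}$ is unsaturated, so $\nu(\bk)\ge2\min_b k_b+1$, as required for Theorem \ref{diag}. In Theorem \ref{multi}(ii), the long interior nodes form a connected diagram with at least two nodes. Choose $i,j$ among them with $k_i$ as large as possible. Then $\nu(\bk)\ge\min(\kappa,k_i+k_j+1)$. This is at least $\kappa-1$, and equals $\kappa$ unless $2(k_i+1)=\kappa$.

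Finally let $G=Spin(7)$ or $Spin(8)$. If the central node is not crossed, then $d=4$, and Proposition \ref{pair} with $a=2$ and two long ends gives $\nu(\bk)\ge\kappa-1$. If it is crossed, use Lemma \ref{twosides}(b), with two long ends for $\Theta$ and the centre for $\Theta'$. Here $\sum_S(k_i+1)\ge\kappa/4+\kappa/4+\kappa/2$, and $J\setminus T$ is unsaturated unless $T$ is the centre alone. Hence $\nu(\bk)\ge\kappa-2$.

\section{Cycles at the edge of the range}

By Proposition \ref{uncross}(b), $\rho(\bk)\le\nu^{\{i\}}(k_i)-1$ for each $i\in J$. Apart from the statement on $Sl(r)$ in Theorem \ref{multi}(ii), the upper bounds in both theorems therefore follow from the next result and the monotonicity of $\rho$.

\begin{proposition}
Let $J=\{i\}$ and $n\ge1$. If $d_i$ is an integer, then $\nu(n-1)=d_in$. If $d_i=10/3$ and $n\not\equiv2\pmod3$, then $\nu(n-1)=\varphi(n)$.
\end{proposition}
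\begin{proof}
Write $a=a_i$, $d=d_i$, and let $q$ be the asserted value. We first find a non-zero class in $H_q(M_n,M_{n-1})$.

Suppose that $d=2a$. Since $\nu(0)\ge2a$, the map $X\to\CC\PP^\infty$ is $(2a+2)$-connected, and $\pi_{2a+2}(X)$ is the kernel of the induced map on $H_{2a+2}$. The extremal weight
$$s_{i_a}\cdots s_{i_1}\Lambda_i=\Lambda_{i_a}-\Lambda_{i_{a-1}}-\alpha_{i_a}$$
is positive on at least two simple coroots: those of the neighbours of $i_a$ off the tail, and for a short end that of $i_{a-1}$. So $X$ has at least two Schubert cells of complex dimension $a+1$, and $H_{2a}(\Omega^2_1X;\QQ)\ne0$. As $\nu(1)>2a$, there is a non-zero class $\zeta\in H_{2a}(M_1;\QQ)$.

Take $\Theta=\Theta_i$. The space $M_1\setminus Y_1\simeq\Hol_1(X^\Theta)$ is an odd sphere or, for $Q^5$, the Stiefel manifold of $2$-frames in $\mathbb R^5$. It has no rational homology in degree $2a$. Hence $\zeta\cdot W\ne0$ for some irreducible component $W$ of $Y_1$ of codimension $a$. Let $W_n\subset Y_n$ be the closure of the set of configurations of $n$ distinct simple poles, each in $W$. It is a subvariety of codimension $an$ missing the image of stabilisation. The product of $n$ copies of $\zeta$, placed in disjoint rectangles, has intersection number $(\zeta\cdot W)^n$ with it. So $\zeta^n\ne0$ in $H_{2an}(M_n,M_{n-1};\QQ)$.

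The other nodes are those of \eqref{bottom}. Take $\FF=\FF_p$, with $p=3$ for $G_2$ and $p=2$ otherwise. In \eqref{cells}, let $E'\subset E$ be formed by $\cA$ and the cells of weight less than $p$. The obstruction to extending a retraction onto $\cA$ over a cell of weight $w$ lies in $H_*(\cA_w)$. For $w=1$ it vanishes because $\xi$ is non-zero in $H_*(E)$, by \eqref{bottom}. For $w=2$ and $p=3$ the group is zero, by \eqref{modthree}. So $H_*(\cA)$ injects into $H_*(E')$.

In weight $n$, the quotient $E/E'$ vanishes below $q+2$. Indeed, $d(n-w)+(d+1)w\ge q+2$ for $w\ge2$ when $p=2$, and $\varphi(n-w)+4w\ge q+2$ for $w\ge3$ when $p=3$. Thus $H_q(\cA_n)\cong H_q(E_n)$. For $p=2$ this group is spanned by the Thom class $\xi^n\ne0$ of $\mathcal D_n$. For $p=3$ it contains a power of the generator of weight $3$ and degree $10$, multiplied by $\xi$ if $n\equiv1$.

It remains to see that our class is not a boundary from $H_{q+1}(\Omega^2_nX,M_n)$. If $d>1$, this group vanishes by the lower bounds. If $d=1$, it is a quotient of $H_{n+1}(M_{n+1},M_n)$, which is spanned by the absolute class $\xi^{n+1}$, so the boundary map is zero.
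\end{proof}

\section{Instantons and calorons}

\noindent{\it i) Instantons.}
When only the affine node is crossed, $M_k$ is the moduli space of framed $K$-instantons of charge $k$ and $\iota_k$ is the map to $\Omega^3_kK$ (\cite{A,Do}, \cite[\S6]{HM}). The affine node is interior for $SU(r)$, $r\ge3$, and is a long end otherwise. Theorem \ref{diag} thus gives the slopes
$$1,\quad2,\quad10/3,\quad4,\quad5,\quad6,\quad8,\quad12$$
for $Sp(r)$, $SU(r)$, $G_2$, $Spin(r)$, $F_4$, $E_6$, $E_7$, $E_8$ respectively.

\head{ii) Calorons.}
The other standard parabolics are the holomorphic counterparts of calorons \cite{GM,HM}; for $SU(2)$ the moduli spaces are identified in \cite{CH}. For $Sl(2)$, Theorem \ref{multi} gives $\rho(k_0,k_1)=\min(k_0,k_1)$. For $Sl(r)$ with $r\ge3$ it gives $\rho(\bk)=2\min k_i+1$ for every parabolic and every multi-degree, except for the Borel subgroup with equal degrees. The following settles that case, and completes the proof of the theorem.

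\begin{proposition}
For $G=Sl(r)$, $r\ge3$, $J=I$ and $\bk=(k,\dots,k)$, the map $\iota_\bk$ is not $(2k+1)$-connected.
\end{proposition}
\begin{proof}
By \cite[\S\S4, 7]{HM}, $M_\bk$ is the space of framed bundles on $\PP^1_x\times\PP^1_z$ with $c_2=k$ which are trivial along $z=0$. In monad terms these are the non-degenerate solutions of $[A,B]+CD=0$ with $A$ invertible, modulo $Gl(k)$. So $M_\bk$ carries a bundle $\cV$ of rank $k$ with an automorphism $A$. Clutching gives a bundle $\hat\cV$ of rank $k$ on $S^1\times M_\bk$.

Its class in $K$-theory extends to $S^1\times\Omega^2_\bk X$. Indeed, a continuous map gives a topological bundle trivialised along $x=\infty$ and $z=\infty$. Its flag along $z=0$ has degree zero, so the trivialisation extends over that line, compatibly with the flag, uniquely up to contractible choice. We get a compactly supported class on $\CC\times\CC^*$, and by Bott periodicity a class $\mathcal I$ on $S^1\times\Omega^2_\bk X$, additive under loop sums. For a monad, the index along the $x$-lines is represented up to sign by the complex $A-z:\cV\to\cV$ over $\CC^*$. With suitable signs, then, $\mathcal I$ restricts to $[\hat\cV]$.

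For $k=1$ the moduli space is $\CC^*\times\CC\times\mathcal O$, where $\mathcal O$ is the space of nilpotent matrices of rank one. We have $c_1(\hat\cV)=c+te$, where $t$ generates $H^1(S^1)$, $e$ generates $H^1(\CC^*)$ and $c=c_1(\cV)$. The class $c$ is pulled back from a generator of $H^2(\PP^{r-1})$ along a fibration with fibre $\CC^{r-1}\setminus0$. It is rationally non-zero since $r\ge3$.

On the loop sum of $k+1$ copies of this space, $c_{k+1}(\mathcal I)=\prod_j(c^{(j)}+te^{(j)})$, and the coefficient of $t$ is non-zero. Translating to the component $\bk$, we find that the slant product $c_{k+1}(\mathcal I)/[S^1]$ is non-zero in $H^{2k+1}(\Omega^2_\bk X;\QQ)$. It vanishes on $M_\bk$, where $\hat\cV$ has rank $k$. So $\iota_\bk$ is not surjective on $H_{2k+1}$.
\end{proof}

\end{document}
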